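\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Re{\operatorname{Re}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\hW}{\widehat{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{The mixed $p$-spin model with complex temperature: the replica symmetric phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Fisher zeros of the mixed $p$-spin model, with Ising or spherical spins and no external field, stay away from the whole replica symmetric interval and accumulate at its endpoints. We deduce a deterministic polynomial time approximation scheme for the partition function throughout this phase. This solves a problem of Bencs, Huang, Lee, Liu and Regts, who obtained zero-freeness and a quasipolynomial algorithm in the second moment regime.
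\end{abstract}

\section{Introduction}
The simplest tool for computing a random partition function $Z_N$ is the second moment method: if
\begin{equation}\label{eq:2mm}
\sup_N \frac{\E Z_N^2}{(\E Z_N)^2}<\infty,
\end{equation}
then $Z_N$ is comparable to its mean with positive probability, and a concentration inequality usually identifies the free energy. In many disordered systems \eqref{eq:2mm} fails well before the phase transition, because the second moment becomes dominated by atypical samples. For real parameters one can go further by truncation or interpolation, using the positivity of the Gibbs weights.

Complex parameters appear in the theory of Yang--Lee \cite{YL} and Fisher \cite{Fisher}, where a phase transition is signaled by zeros of $Z_N$ approaching the real axis. They also appear in Barvinok's method \cite{Bar}, which turns a zero-free region into an algorithm. The weights then oscillate, and $Z_N$ is typically exponentially smaller than the sum of their moduli. For the mixed $p$-spin model, Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} carried out this program in the range where \eqref{eq:2mm} holds, and left open its extension to the full replica symmetric phase. The present paper provides that extension.

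\smallskip
The model is defined as follows. Fix $D\ge2$ and $\gamma_2,\dots,\gamma_D\ge0$, not all zero, and set
\[
\xi(s)=\sum_{p=2}^D\gamma_p^2s^p,\qquad \lambda=\xi''(0)=2\gamma_2^2 .
\]
With independent standard Gaussian couplings $g_{i_1\dots i_p}$, the \textit{Hamiltonian} is
\begin{equation}\label{eq:H}
H_N(\sigma)=\sum_{p=2}^D\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^N g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},\qquad \sigma\in\R^N .
\end{equation}
Thus $\E H_N(\sigma)H_N(\tau)=N\xi(\sigma\cdot\tau/N)$. Let $\mu$ be the uniform probability measure on either $\{-1,1\}^N$ (\textit{Ising spins}) or $\{|\sigma|^2=N\}$ (\textit{spherical spins}). All our results hold in both cases. For $\beta\in\C$, the \textit{partition function} and its normalized version are
\[
Z_N(\beta)=\int e^{\beta H_N(\sigma)}\mu(\di\sigma),\qquad
W_N(\beta)=\frac{Z_N(\beta)}{\E Z_N(\beta)}=e^{-N\beta^2\xi(1)/2}Z_N(\beta).
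\]

For real $b$, the free energy $F(b)=\lim_N N^{-1}\E\log Z_N(b)$ exists \cite{Pan,Tal06,Chen13}. It is standard that $F$ grows at most linearly, and that $F(b)-b^2\xi(1)/2$ is non-positive and non-increasing on $[0,\infty)$. Hence
\[
\beta_c=\sup\{b\ge0:\ F(b)=b^2\xi(1)/2\}
\]
is finite. The interval $(-\beta_c,\beta_c)$ is the \textit{replica symmetric phase}. For $1<q\le2$ we also set
\[
\beta_q=\sup\{b\ge0:\ \sup\nolimits_N\E W_N(b)^q<\infty\}.
\]
Then $\beta_2>0$ is the threshold for \eqref{eq:2mm}. It equals $\beta_c$ in the Sherrington--Kirkpatrick model, but in general it is smaller. For Ising spins and $\xi(s)=s^p$, for instance, $\beta_2\to\sqrt{\log2}$ and $\beta_c\to\sqrt{2\log 2}$ as $p\to\infty$, see \cite{Tal00}.

\begin{remark}
The letter $b$ always denotes a real inverse temperature. An event holds with high probability if its probability tends to $1$ as $N\to\infty$. Constants may depend on $\xi$ and on the range of $\beta$ under consideration, but not on $N$.
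\end{remark}

We first show that the gap between $\beta_2$ and $\beta_c$ is filled by fractional moments.

\begin{theorem}\label{th:moments}
One has $\lim_{q\downarrow1}\beta_q=\beta_c$.
\end{theorem}

Let $\vartheta(\beta)\in[0,\pi/2]$ be the angle between $\beta$ and the real line, with $\vartheta(0)=0$, and define
\begin{equation}\label{eq:Omega}
\Omega=\bigcup_{1<q\le2}\left\{\beta\in\C:\ |\beta|\exp\left(\frac{2-q}{2\sqrt{q-1}}\,\vartheta(\beta)\right)<\beta_q\right\}.
\end{equation}
This set is open and star-shaped with respect to $0$. Since $\beta_q$ is non-increasing in $q$, Theorem \ref{th:moments} gives
\begin{equation}\label{eq:incl}
(-\beta_c,\beta_c)\cup\{|\beta|<\beta_2\}\subset\Omega\subset\{|\beta|<\beta_c\}.
\end{equation}
We recall in Claim \ref{cl:lambda} that $\lambda\beta_c^2\le1$. Therefore, with $G_1,G_2,\dots$ independent standard real Gaussians,
\begin{equation}\label{eq:Winf}
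W_\infty(\beta)=(1-\lambda\beta^2)^{1/4}\exp\left(\sum_{k\ge1}\frac{(\sqrt\lambda\,\beta)^k}{\sqrt{2k}}\,G_k\right)
\end{equation}
is almost surely analytic and non-vanishing in $|\beta|<\beta_c$. Here is our main result.

\begin{theorem}\label{th:main}
Let $\cC\subset\Omega$ be compact. Then $W_N$ converges in law to $W_\infty$ in the space of continuous functions on $\cC$, and with high probability $Z_N$ has no zeros in $\cC$. In particular, for every $0<b<\beta_c$ there is a fixed complex neighborhood of $[-b,b]$ which, with high probability, contains no zero of $Z_N$.
\end{theorem}

\begin{remark}
It follows that for every $|b|<\beta_c$ the variable $\log W_N(b)$ converges in law to a Gaussian with mean $\frac14\log(1-\lambda b^2)$ and variance $-\frac12\log(1-\lambda b^2)$.
\end{remark}

The classical argument of Yang and Lee shows that the interval cannot be enlarged.

\begin{theorem}\label{th:pinch}
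For every $\epsilon>0$ there exists $c>0$ such that, with high probability, $Z_N$ has at least $cN$ zeros in $|\beta-\beta_c|<\epsilon$, counted with multiplicity.
\end{theorem}

Let $T_K$ be the Taylor polynomial of degree $K$ of $\log Z_N$ at $\beta=0$. We do not expect the disc $|\beta|<\beta_c$ to be zero-free in general, see Section \ref{sec:conj}. Nevertheless, the truncated high temperature expansion is accurate in the whole phase.

\begin{corollary}\label{cor:taylor}
For every $0<b<\beta_c$ there exist $\kappa>0$ and $\rho<1$ such that, with high probability,
\[
\sup_{\beta\in[-b,b]}|\log Z_N(\beta)-T_K(\beta)|\le N\rho^K\qquad\text{for all }2\le K\le\kappa N .
\]
\end{corollary}

Evaluating $T_K$ directly, with $K$ of order $\log (N/\eta)$, gives accuracy $\eta$ in quasipolynomial time. This can be improved to polynomial time. We count operations on real numbers, including $\exp$ and $\log$, at unit cost.

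\begin{theorem}\label{th:alg}
Let $\cC\subset\Omega$ be compact, for example $\cC=[-b,b]$ with $b<\beta_c$. There is a deterministic algorithm which, given the coefficients of $H_N$, a point $\beta\in\cC$ and $\eta\in(0,1/2)$, returns a number $\widehat Z$ after at most $(N/\eta)^C$ operations, and has the following property. With high probability,
\[
|\widehat Z-Z_N(\beta)|\le\eta\,|Z_N(\beta)|
\]
simultaneously for all $\beta\in\cC$ and all $\eta\in(0,1/2)$.
\end{theorem}

Our problem is related to the analysis of the Curie--Weiss model at complex temperature by Shamis and Zeitouni \cite{SZ}. The link, which is also exploited in \cite{BHLLR}, is that the covariance of $W_N$ is a Curie--Weiss partition function:
\begin{equation}\label{eq:CW}
\E W_N(\beta)\overline{W_N(\beta')}=Z^{\rm CW}_N(\beta\overline{\beta'}),\qquad
Z^{\rm CW}_N(z)=\iint e^{zN\xi(\sigma\cdot\tau/N)}\mu(\di\sigma)\mu(\di\tau).
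\end{equation}
For Ising spins and $\xi(s)=s^2/2$, this is the function studied in \cite{SZ}. There, the Hubbard--Stratonovich transformation separates the contribution $(1-z)^{-1/2}$ of the saddle point at the origin from that of the other saddle points, and the zeros are located by a uniform comparison with the main term. Our splitting of the random function $W_N$ itself is loosely analogous. The part corresponding to the origin is its Taylor polynomial of degree $\kappa N$, with $\kappa$ small. Beyond $\beta_2$, the other saddle points make the remainder exponentially large in $L^2$. The main step, Proposition \ref{prop:approx}, shows that it is exponentially small in $L^1$.

\smallskip
We now compare with earlier work. In \cite{BHLLR}, zero-freeness and an algorithm with running time $N^{C\log(N/\eta)}$ are obtained on compact subsets of $|\beta|<\beta_2$. The color coding algorithm of Harbuzova, Lepsveridze, Majid and Moitra \cite{HLMM}, for Ising spins, also concerns the second moment regime. For models on random regular graphs, such as the hard-core model and colorings, zero-freeness up to the replica symmetry breaking threshold was recently proved by Chen, Wang and Zhang \cite{CWZ}. For real $\beta$, the log-normal limit is due to Aizenman, Lebowitz and Ruelle \cite{ALR} in the Sherrington--Kirkpatrick model; see \cite{BB} for mixed models at high temperature. For certain pure models, the convergence $W_N(b)\to1$ for all $b<\beta_c$ was obtained through the Parisi formula in \cite{Chen19,JLM}. The exponential growth rate of $\E Z_N(b)^q$ was studied by Talagrand \cite{Tal07}, and Theorem \ref{th:moments} is close in spirit to results of Junk and Lacoin \cite{JL} on directed polymers.

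Several of our tools are known. Claim \ref{cl:coef} is an estimate of the type used for the low degree likelihood ratio \cite{KWB}, and Claim \ref{cl:planted} is a form of the planting argument \cite{AC}. Lemma \ref{lem:spiral} is the contractivity of the Ornstein--Uhlenbeck semigroup at complex times \cite{Weissler,Epperson,LP}. The idea of combining such contractivity with the Schwarz lemma appears, on the discrete cube, in work of Eskenazis and Ivanisvili \cite{EI}. We include the proofs of the versions that we need.

\smallskip
Our theorems identify the zero-free interval around the origin on the real line, but not the largest zero-free domain in the plane. We return to this in Section \ref{sec:conj}.

\section{Integral representation and preliminaries}
From now on we usually omit the subscript $N$. Let $g$ be the vector of all couplings, and write $H(\sigma)=g\cdot\varphi(\sigma)$, so that $\varphi(\sigma)\cdot\varphi(\tau)=N\xi(\sigma\cdot\tau/N)$. The operators $\nabla$ and $\Delta$ act on $g$, and the dot product is bilinear. We write $\mu[\,\cdot\,]$ for the average over independent replicas $\sigma^1,\sigma^2,\dots$ with law $\mu$, and set $R_{ij}=\sigma^i\cdot\sigma^j/N$ and $R=R_{12}$. The letter $G$ denotes a standard Gaussian variable. Finally,
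\[
W(\beta)=\sum_{k\ge0}w_k\beta^k,\qquad S_K(\beta)=\sum_{k\le K}w_k\beta^k .
\]
The coefficients $w_k$ are real, and $w_0=1$.

\begin{proposition}\label{prop:rep}
For $\beta_1,\dots,\beta_n\in\C$,
\begin{equation}\label{eq:rep}
\E\prod_{i=1}^nW(\beta_i)=\mu\Big[\exp\Big(N\sum_{i<j}\beta_i\beta_j\xi(R_{ij})\Big)\Big].
\end{equation}
In particular, \eqref{eq:CW} holds, and
\begin{equation}\label{eq:wk}
\|w_k\|_2^2=\frac{N^k}{k!}\,\mu[\xi(R)^k].
\end{equation}
Moreover, if $Y$ is a smooth function of $g$ such that $Y$ and $\nabla Y$ grow at most exponentially, then
\begin{equation}\label{eq:ibp}
\E[Y\,\beta W'(\beta)]=\E[\nabla Y\cdot\nabla W(\beta)].
\end{equation}
\end{proposition}
\begin{proof}
The mean of $\exp(\sum_i\beta_iH(\sigma^i))$ is $\exp(\frac N2\sum_{i,j}\beta_i\beta_j\xi(R_{ij}))$, and the terms with $i=j$ cancel the normalization of $W$. This gives \eqref{eq:rep}. Comparing Taylor coefficients for $n=2$ gives \eqref{eq:wk}. Next, $W$ is an average of the functions $\exp(\beta g\cdot\varphi-\beta^2|\varphi|^2/2)$, and direct differentiation of these shows that $\beta W'=g\cdot\nabla W-\Delta W$. Gaussian integration by parts yields \eqref{eq:ibp}.
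\end{proof}

The next two claims control the contribution of small overlaps to $Z^{\rm CW}_N$ and to its Taylor coefficients.

\begin{claim}\label{cl:local}
The odd moments of $R$ vanish, and $\mu[R^m]\le N^{-m/2}\E|G|^m$ for all $m$. If $b_1>0$ and $\lambda b_1^2<1$, then there exist $\delta>0$ and $C_0\ge1$ such that
\begin{equation}\label{eq:local}
\mu\big[e^{b^2N\xi(R)}\mathbf 1_{\{\xi(R)\le\delta\}}\big]\le C_0\qquad\text{for all }N\text{ and }0\le b\le b_1 .
\end{equation}
\end{claim}
\begin{proof}
The law of $R$ is symmetric. For Ising spins, $\mu[e^{uNR}]=\cosh^Nu$, and the Taylor coefficients of $\cosh u$ are bounded by those of $e^{u^2/2}$. For spherical spins, $\mu[R^{2l}]=(2l-1)!!/(N(N+2)\cdots(N+2l-2))$. This proves the moment bound. By the Hubbard--Stratonovich transformation, for $0\le z<1$,
\begin{equation}\label{eq:HS}
\mu\big[e^{zNR^2/2}\big]=\E\,\mu\big[e^{\sqrt{zN}\,GR}\big]\le\E e^{zG^2/2}=(1-z)^{-1/2}.
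\end{equation}
Fix $z\in(\lambda b_1^2,1)$, and choose $s_0>0$ so that $b_1^2|\xi(s)|\le zs^2/2$ for $|s|\le s_0$. Put $\delta=zs_0^2/(2b_1^2)$. Then $b^2\xi(s)\le zs^2/2$ whenever $\xi(s)\le\delta$, and \eqref{eq:local} follows from \eqref{eq:HS}.
\end{proof}
Since $|\xi(s)|\le\xi(1)s^2$ on $[-1,1]$, the bound \eqref{eq:HS} also confirms that $\beta_2>0$.

\begin{claim}\label{cl:coef}
Let $\zeta(s)=\sum_{p=2}^Dc_ps^p$ with $c_p\ge0$, and let $v\ge1$ and $K\ge1$. Let $\cA$ be a real linear functional on polynomials in $s$ such that $\cA(s^m)\le(v/N)^{m/2}\E|G|^m$ for $2\le m\le DK$. Then, with $x=\sqrt{vDK/N}$,
\[
\frac{N^k}{k!}\,\cA(\zeta^k)\le\left(\frac{2v\,\zeta(x)}{x^2}\right)^k,\qquad1\le k\le K .
\]
\end{claim}
\begin{proof}
Since $\E|G|^{m+2}=(m+1)\E|G|^m$, the Cauchy--Schwarz inequality gives $\E|G|^{m+1}\le\sqrt{m+1}\,\E|G|^m$. Also, $\E G^{2k}\le2^kk!$. Hence, for $2k\le m\le Dk$,
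\[
\frac{N^k}{k!}\,\cA(s^m)\le(2N)^k\Big(\frac vN\Big)^{m/2}(DK)^{m/2-k}=(2v)^kx^{m-2k}.
\]
The polynomial $\zeta^k$ is a combination of these monomials with non-negative coefficients.
\end{proof}

The following fact is well known. The comparison with the spherical model is due to Comets \cite{Comets}.

\begin{claim}\label{cl:lambda}
One has $\lambda\beta_c^2\le1$.
\end{claim}
\begin{proof}
Suppose that $t=b\sqrt\lambda>1$. By Jensen's inequality, $\E\log W(b)$ can only increase if we first average $W(b)$ over the couplings with $p\ge3$, and then over rotations of the spin space, which preserve the law of $H$. The result of this averaging is the normalized partition function of the spherical model with $\xi(s)=s^2/2$ at inverse temperature $t$. The free energy of that model is $t-\frac12\log t-\frac34$, see \cite{KTJ,BL}, which is smaller than $t^2/4$. Hence $F(b)<b^2\xi(1)/2$.
\end{proof}

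Apply Claim \ref{cl:coef} with $\zeta=\xi$, $v=1$ and $\cA(s^m)=\mu[R^m]$, and note that $2\xi(x)/x^2\to\lambda$ as $x\to0$. In view of \eqref{eq:wk} and Claim \ref{cl:lambda}, for every $0<r<\beta_c$ there exist $\kappa>0$ and $\rho_0\in(r\sqrt\lambda,1)$ such that
\begin{equation}\label{eq:low}
r^k\|w_k\|_2\le\rho_0^k,\qquad0\le k\le\kappa N .
\end{equation}

We will also use Gaussian concentration \cite[Theorem 5.5]{BLM}: if $Y$ is a real smooth function of $g$ with $|\nabla Y|^2\le V$, then
\begin{equation}\label{eq:conc}
\E e^{s(Y-\E Y)}\le e^{s^2V/2},\qquad s\in\R .
\end{equation}
This applies to $Y=\log W(b)$ with $V=b^2\xi(1)N$, because $\nabla Y$ is an average of the vectors $b\varphi(\sigma)$.

\section{Proof of Theorem \ref{th:moments}}
We play two estimates on $\E W^{1+\epsilon}$ against each other. The first says that its exponential growth rate is at most of order $\epsilon^2$. The second says that once this moment exceeds a certain constant, its growth rate at any lower temperature is at least of order $\epsilon$.

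\begin{claim}\label{cl:planted}
For $0<b<\beta_c$ and $\epsilon>0$,
\[
\limsup_{N\to\infty}\frac1N\log\E W(b)^{1+\epsilon}\le\frac{\epsilon^2b^2\xi(1)}2 .
\]
\end{claim}
\begin{proof}
Let $Y(g)=\log W(b)$ and $V=b^2\xi(1)N$. By a Gaussian shift, for real $s$,
\[
\E W(b)^{1+s}=\int\E\, e^{sY(g+b\varphi(\sigma))}\,\mu(\di\sigma).
\]
The shift replaces $H(\tau)$ by $H(\tau)+bN\xi(\sigma\cdot\tau/N)$. The orthogonal maps that preserve $\mu$ act transitively on its support and preserve the law of $H$. Therefore $m_N=\E Y(g+b\varphi(\sigma))$ does not depend on $\sigma$, and \eqref{eq:conc} gives
\begin{equation}\label{eq:planted}
\log\E W(b)^{1+s}\le s\,m_N+s^2V/2,\qquad s\in\R .
\end{equation}
Take $s=-t$ with $0<t<1$. By Jensen's inequality the left side is at least $(1-t)\E\log W(b)$, which is $o(N)$ because $b<\beta_c$. Thus $\limsup m_N/N\le tb^2\xi(1)/2$ for every such $t$, and so $\limsup m_N/N\le0$. Now take $s=\epsilon$ in \eqref{eq:planted}.
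\end{proof}

\begin{claim}\label{cl:gronwall}
Let $0<b_1<\beta_c$. There exist $\delta,C_1>0$ such that for all $N$, $0<b<b_1$ and $0<\epsilon\le1$,
\[
\E W(b)^{1+\epsilon}\le C_1+e^{-\epsilon\delta N(b_1^2-b^2)/2}\,\E W(b_1)^{1+\epsilon}.
\]
\end{claim}
\begin{proof}
Put $q=1+\epsilon$ and $f(t)=\E W(\sqrt t)^q$ for $0<t\le b_1^2$. Write $W=W(\sqrt t)$, and let $\langle\cdot\rangle$ be the average over two independent samples from the Gibbs measure at inverse temperature $\sqrt t$. Then $|\nabla W|^2=tNW^2\langle\xi(R)\rangle$, and \eqref{eq:ibp} with $Y=W^{q-1}$ gives
\begin{equation}\label{eq:fprime}
f'(t)=\frac{q\epsilon N}2\,\E\big[W^q\langle\xi(R)\rangle\big].
\end{equation}
By Claim \ref{cl:lambda} we may take $\delta$ and $C_0$ as in Claim \ref{cl:local}. Let $A=\{\xi(R)\le\delta\}$. Since $0\le\langle\mathbf 1_A\rangle\le1$ and $q\le2$, Jensen's inequality yields
\[
\E\big[W^q\langle\mathbf 1_A\rangle\big]\le\E\big[(W^2\langle\mathbf 1_A\rangle)^{q/2}\big]
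\le\big(\E[W^2\langle\mathbf 1_A\rangle]\big)^{q/2}
=\mu\big[e^{tN\xi(R)}\mathbf 1_A\big]^{q/2}\le C_0 .
\]
We insert the pointwise bound $\xi(R)\ge\delta-(\delta+\xi(1))\mathbf 1_A$ in \eqref{eq:fprime}, and obtain
\[
f'(t)\ge a\,(f(t)-C_1),\qquad a=\frac{q\epsilon\delta N}2,\quad C_1=C_0\Big(1+\frac{\xi(1)}\delta\Big).
\]
Hence $e^{-at}(f(t)-C_1)$ is non-decreasing. Compare its values at $b^2$ and $b_1^2$, and use $q\ge1$.
\end{proof}

Now let $0<b<b_1<\beta_c$, and choose $\epsilon\in(0,1]$ with $\epsilon b_1^2\xi(1)<\delta(b_1^2-b^2)$. By Claim \ref{cl:planted} at $b_1$, the last term in Claim \ref{cl:gronwall} tends to $0$. Thus $\sup_N\E W(b)^{1+\epsilon}<\infty$, and $\beta_{1+\epsilon}\ge b$.

Conversely, suppose that $\sup_N\E W(b)^q<\infty$ for some $q>1$. Since $\E W(b)=1$, H\"older's inequality shows that $\P(W(b)\ge1/2)$ is bounded away from $0$. By \eqref{eq:conc}, this forces $\E\log W(b)\ge-C\sqrt N$, so that $b\le\beta_c$. Hence $\beta_q\le\beta_c$ for all $q$, and the theorem follows.
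\qed

\section{Proof of Theorem \ref{th:main}}

\subsection{Moments at complex temperature}
We transport the bound of Theorem \ref{th:moments} from the real line into the plane along logarithmic spirals.

\begin{lemma}\label{lem:spiral}
Let $1<q\le2$ and $\Phi(\beta)=\E(1+|W(\beta)|^2)^{q/2}$. Let $b>0$, and let $\omega=e^{i\theta}$ with $\cos\theta\ge(2-q)/q$. Then $t\mapsto\Phi(be^{-\omega t})$ is non-increasing on $[0,\infty)$.
\end{lemma}
\begin{proof}
Write $\beta=be^{-\omega t}$, $W=W(\beta)$, $U=1+|W|^2$ and $Y=U^{q/2-1}\overline W$. By \eqref{eq:ibp},
\[
\frac{\di}{\di t}\Phi(\beta)=-q\Re\big(\omega\,\E[Y\beta W'(\beta)]\big)=-q\,\E\Re(\omega\,\nabla Y\cdot\nabla W).
\]
With $\alpha=1-q/2\ge0$, a direct computation gives
\[
\nabla Y\cdot\nabla W=U^{-\alpha}\left[\Big(1-\alpha\frac{|W|^2}U\Big)|\nabla W|^2-\alpha\frac{\overline W^2}U\,\nabla W\cdot\nabla W\right].
\]
The first term in the brackets is real and at least $(1-\alpha)|\nabla W|^2$. The second has modulus at most $\alpha|\nabla W|^2$. Since $(1-\alpha)\cos\theta\ge\alpha$ by assumption, we get $\Re(\omega\,\nabla Y\cdot\nabla W)\ge0$.
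\end{proof}

\begin{claim}\label{cl:L1}
For every compact $\cC\subset\Omega$ one has $\sup_N\E\sup_{\cC}|W|<\infty$.
\end{claim}
\begin{proof}
Fix $q\in(1,2]$, and let $\theta\in(0,\pi/2]$ satisfy $\cos\theta=(2-q)/q$. Then $\cot\theta=(2-q)/(2\sqrt{q-1})$. Set $b(\beta)=|\beta|e^{\vartheta(\beta)\cot\theta}$, which is a continuous function on $\C$. Every $\beta\ne0$ with $\Re\beta\ge0$ can be written as
\[
\beta=b(\beta)\exp(-te^{\pm i\theta}),\qquad t=\vartheta(\beta)/\sin\theta .
\]
Also, $\Phi(-\beta)=\Phi(\beta)$, since $-H$ has the same law as $H$. We apply Lemma \ref{lem:spiral} with $\omega=e^{\pm i\theta}$ and then with $\omega=1$. This shows that whenever $b(\beta)\le b'$,
\[
\E|W(\beta)|^q\le\Phi(\beta)\le\Phi(b(\beta))\le\Phi(b')\le1+\E W(b')^q .
\]
By \eqref{eq:Omega}, every point of $\Omega$ therefore has a neighborhood on which $\E|W(\beta)|$ is bounded uniformly in $N$. The claim follows from Cauchy's formula and compactness.
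\end{proof}

\subsection{Reduction to the saddle point at the origin}
The following is our main estimate.

\begin{proposition}\label{prop:approx}
Let $\cC\subset\Omega$ be compact. There exist $r<\beta_c$ with $\cC\subset\{|\beta|<r\}$, and constants $\kappa,C>0$ and $\rho_0,\rho<1$, such that \eqref{eq:low} holds and
\begin{equation}\label{eq:approx}
\E\sup_{\cC}|W-S_K|\le C\rho^K,\qquad0\le K\le\kappa N .
\end{equation}
\end{proposition}
\begin{proof}
The domain $\Omega$ is bounded and star-shaped, so there is a conformal map $\psi$ from $\Omega$ onto the unit disc with $\psi(0)=0$. Choose $0<\rho_1<\rho_2<1$ such that $|\psi|\le\rho_1$ on $\cC$, and let $\cC'=\{|\psi|\le\rho_2\}$. By \eqref{eq:incl}, the compact set $\cC'$ lies in $\{|\beta|<r\}$ for some $r<\beta_c$. Take $\kappa$ and $\rho_0$ as in \eqref{eq:low}. Then $\E\sup_{\cC'}|S_K|\le(1-\rho_0)^{-1}$ for $K\le\kappa N$. Together with Claim \ref{cl:L1}, this gives $\E\sup_{\cC'}|W-S_K|\le C$.

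The function $W-S_K$ vanishes to order at least $K+1$ at $0$, so $(W-S_K)/\psi^{K+1}$ is analytic in $\Omega$. By the maximum principle,
\[
\sup_{\cC}|W-S_K|\le(\rho_1/\rho_2)^{K+1}\sup_{\cC'}|W-S_K| .
\]
Taking expectations proves \eqref{eq:approx}.
\end{proof}

It remains to identify the main term.

\begin{lemma}\label{lem:limit}
Let $r$ and $\kappa$ be as in \eqref{eq:low}. Then $S_{\lfloor\kappa N\rfloor}$ converges in law to $W_\infty$ in the space of continuous functions on $\{|\beta|\le r\}$.
\end{lemma}
\begin{proof}
For fixed $n$, the vector $(\sqrt NR_{ij})_{1\le i<j\le n}$ converges in law to a vector $(G_{ij})$ of independent standard Gaussians. For Ising spins this is the multivariate central limit theorem. For spherical spins one first writes each replica as a normalized Gaussian vector. By Claim \ref{cl:local} and the bound $|\xi(R)|\le\xi(1)R^2$, all mixed moments of the variables $N\xi(R_{ij})$ converge to those of $\lambda G_{ij}^2/2$. Hence each Taylor coefficient at the origin of the right side of \eqref{eq:rep} converges to the corresponding coefficient of
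\[
\prod_{i<j}\E e^{\lambda\beta_i\beta_jG_{ij}^2/2}=\prod_{i<j}(1-\lambda\beta_i\beta_j)^{-1/2}=\E\prod_{i=1}^nW_\infty(\beta_i).
\]
The last equality holds because the series $X(\beta)$ in the exponent of \eqref{eq:Winf} is Gaussian, with $\E X(\beta)X(\beta')=-\frac12\log(1-\lambda\beta\beta')$. In other words, all mixed moments of $w_1,w_2,\dots$ converge to those of the Taylor coefficients of $W_\infty$.

Let $\ell_1,\ell_2,\dots$ be the Taylor coefficients of $\log W$ at $0$. Each $\ell_k$ is a universal polynomial in $w_1,\dots,w_k$, so the mixed moments of the $\ell_k$ converge to those of the coefficients of $\log W_\infty$. The latter are jointly Gaussian, possibly degenerate. By the method of moments, $(\ell_1,\dots,\ell_k)$ converges in law to these coefficients. Since $w_1,\dots,w_k$ are in turn polynomials in $\ell_1,\dots,\ell_k$, for each fixed $k$ the polynomial $S_k$ converges in law to the Taylor polynomial of $W_\infty$ of degree $k$.

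Finally, the Taylor series of $W_\infty$ almost surely converges uniformly on $|\beta|\le r$, while \eqref{eq:low} gives
\[
\E\sup_{|\beta|\le r}|S_{\lfloor\kappa N\rfloor}-S_k|\le\frac{\rho_0^{k+1}}{1-\rho_0},\qquad k\le\kappa N .
\]
We conclude by letting $N\to\infty$ and then $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By Proposition \ref{prop:approx} with $K=\lfloor\kappa N\rfloor$ and Lemma \ref{lem:limit}, $W_N$ converges in law to $W_\infty$ on $\cC$. The functions without zeros form an open subset of the space of continuous functions on $\cC$, and $W_\infty$ belongs to it almost surely. Hence $W_N$ belongs to it with high probability. The last assertion of the theorem follows from \eqref{eq:incl}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:taylor}}
Apply Proposition \ref{prop:approx} with $\cC=[-b,b]$, and increase $\rho$ so that $\rho\ge b/r$. Let $K_*=\lfloor\kappa N\rfloor$ and $S=S_{K_*}$. By Lemma \ref{lem:limit}, with high probability $S$ has no zeros in $|\beta|\le r$, and $M_N=\sup_{|\beta|\le r}|\log S|$ is bounded in probability. Here the branch is fixed by $\log S(0)=0$.

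The Taylor coefficients of $\log S$ and $\log W$ agree up to order $K_*$. So for $2\le K\le K_*$, the polynomial $T_K$ is also the Taylor polynomial of $N\beta^2\xi(1)/2+\log S$. Cauchy's estimates give, on $[-b,b]$,
\[
|\log Z-T_K|\le|\log W-\log S|+\frac{b}{r-b}\,M_N\rho^K .
\]
By \eqref{eq:approx} and Markov's inequality, with high probability $|W-S|\le\sqrt N\rho^{K_*}$ on $[-b,b]$. On this interval $W>0$ and $S\ge e^{-M_N}$. Hence, with high probability,
\[
|\log W-\log S|\le2e^{M_N}\sqrt N\rho^{K_*}\qquad\text{on }[-b,b].
\]
Since $M_N$ is bounded in probability, the corollary follows.
\qed

\section{Proof of Theorem \ref{th:pinch}}
We may assume that $\epsilon<\beta_c$. Let $\mathcal D=\{|\beta-\beta_c|<\epsilon\}$ and $I=[\beta_c-\epsilon/2,\beta_c+\epsilon/2]$, and put $u(b)=F(b)-b^2\xi(1)/2$. By \eqref{eq:CW}, $\E|W(\beta)|^2\le e^{N|\beta|^2\xi(1)}$. Cauchy's formula and Markov's inequality then give $\sup_{\mathcal D}|W|\le e^{CN}$ with high probability. By \eqref{eq:conc} and the convexity of $\log Z$ on the real line, $N^{-1}\log W\to u$ uniformly on $I$, in probability.

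Suppose that the theorem fails. Then we can find $N_j\to\infty$, and a realization of the couplings for each $j$, such that $W_{N_j}$ has $n_j\le N_j/j$ zeros in $\mathcal D$ and
\[
\sup_{\mathcal D}|W_{N_j}|\le e^{CN_j},\qquad\sup_I\big|N_j^{-1}\log W_{N_j}-u\big|\le1/j .
\]
Let $B_j$ be the Blaschke product for $\mathcal D$ formed with these zeros. The function $h_j=N_j^{-1}\log|W_{N_j}/B_j|$ is harmonic in $\mathcal D$, and $h_j\le C$ by the maximum principle. The Blaschke factor with zero at $a$ has modulus between $|\beta-a|/(2\epsilon)$ and $1$, so
\[
\int_I\big|\log|B_j(b)|\big|\,\di b\le C'n_j=o(N_j).
\]
Thus $h_j\to u$ in $L^1(I)$. By Harnack's theorem, a subsequence of $h_j$ converges locally uniformly to a harmonic function, which must equal the continuous function $u$ on $I$. Hence $u$ is real analytic on $I$. This is impossible, since $u=0$ to the left of $\beta_c$ and $u<0$ to its right.
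\qed

\section{Proof of Theorem \ref{th:alg}}
The theorem is a consequence of the following statement.

\begin{proposition}\label{prop:alg}
Let $\cC\subset\Omega$ be compact. There exist $C>0$ and $\rho<1$ such that, for all $N\ge2$ and all integers $K\ge\log N$, one can compute from the coefficients of $H$, in $e^{CK}$ operations, a polynomial $\hW_K$ satisfying
\[
\E\sup_{\cC}|W-\hW_K|\le C\rho^K .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:alg}]
By Markov's inequality and a union bound, with high probability $\sup_{\cC}|W-\hW_K|\le\rho^{K/2}$ for all $K\ge\log N$. By Theorem \ref{th:main}, with high probability $\inf_{\cC}|W|\ge1/N$. Take the smallest integer $K\ge\log N$ with $\rho^{K/2}\le\eta/N$, and return $\widehat Z=e^{N\beta^2\xi(1)/2}\hW_K(\beta)$. Since $K=O(\log(N/\eta))$, the cost is polynomial in $N/\eta$.
\end{proof}

We turn to Proposition \ref{prop:alg}. Let $r,\kappa,\rho_0$ be as in Proposition \ref{prop:approx}, with $\rho_0>r\sqrt\lambda$. We are free to decrease $\kappa$, and assume $\kappa\le1/e$.

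The case $K>\kappa N$ is settled by brute force. By \eqref{eq:wk}, $\|w_k\|_2^2\le(eN\xi(1)/k)^k$, so $r^k\|w_k\|_2\le2^{-k}$ for $k\ge4er^2\xi(1)N$. Take $\hW_K=S_{K'}$ with $K'=\max(K,\lceil4er^2\xi(1)N\rceil)=O(K)$. The expected error is at most $2^{-K}$. To compute $S_{K'}$, expand $H,H^2,\dots,H^{K'}$ in monomials and integrate each monomial. There are at most $2^{N+DK'}=e^{O(K)}$ of them.

From now on, $\log N\le K\le\kappa N$. We set
\[
L=\log(N/K)\in[1,K],\qquad n=\lceil K/L\rceil\le2K/L,\qquad y=(N/K)^{1/4}.
\]

\subsection{Construction of the approximation}
The plan is to expand $S_K$ around a Gaussian integral, keeping $n$ orders of the expansion. Write $H=H_2+H_+$ and $\xi=\xi_2+\xi_+$, where $H_2$ and $\xi_2$ are the terms with $p=2$. For $\sigma\in\R^N$, define polynomials $\Psi_{k,j}(\sigma)$ by
\begin{equation}\label{eq:Psi}
\exp\Big(\beta(H_2+tH_+)(\sigma)-\frac{\beta^2N}2(\xi_2+t^2\xi_+)\big(|\sigma|^2/N\big)\Big)=\sum_{0\le j\le k}\beta^kt^j\,\Psi_{k,j}(\sigma).
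\end{equation}
Taking $t=1$ and integrating against $\mu$ gives $w_k=\sum_j\mu(\Psi_{k,j})$.

For spherical spins put $\Lambda=\mu$. For Ising spins, let $\mathsf b=\frac12(\delta_1+\delta_{-1})$, let $\mathsf n$ be the standard Gaussian measure on $\R$, and define the signed measure
\begin{equation}\label{eq:Lambda}
\Lambda=\sum_{\substack{A\subset\{1,\dots,N\}\\|A|\le n}}\ \bigotimes_{i\in A}(\mathsf b-\mathsf n)\otimes\bigotimes_{i\notin A}\mathsf n .
\end{equation}
Without the restriction on $|A|$, this sum would equal $\mu$. In both cases we define
\begin{equation}\label{eq:hW}
\hW_K(\beta)=\sum_{k\le K}\beta^k\sum_{j\le\min(k,n)}\Lambda(\Psi_{k,j}).
\end{equation}

\subsection{The error}
Multiply the left side of \eqref{eq:Psi} by the same expression at $(\tau,\beta',t')$. The expectation of the product is $\exp(\beta\beta'N(\xi_2+tt'\xi_+)(\sigma\cdot\tau/N))$. We compare coefficients, and integrate in $\sigma$ and $\tau$ against a deterministic signed measure $\nu$ with finite moments. This shows that the variables $\nu(\Psi_{k,j})$ are orthogonal in $L^2$, and that for $z\ge0$,
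\begin{equation}\label{eq:orth}
\sum_{j\le k}z^j\|\nu(\Psi_{k,j})\|_2^2=\frac{N^k}{k!}\,\cA_\nu\big((\xi_2+z\xi_+)^k\big).
\end{equation}
Here, in multi-index notation,
\begin{equation}\label{eq:Anu}
\cA_\nu(s^m)=\iint\Big(\frac{\sigma\cdot\tau}N\Big)^m\nu(\di\sigma)\nu(\di\tau)=\frac{m!}{N^m}\sum_{|d|=m}\frac{\nu(\sigma^d)^2}{d!}.
\end{equation}

\begin{claim}\label{cl:gauss}
Let $v=1+4yDK/N$. For $2\le m\le DK$,
\[
\cA_{\mu-\Lambda}(s^m)\le y^{-n}(v/N)^{m/2}\,\E|G|^m .
\]
\end{claim}
\begin{proof}
Only Ising spins need to be considered. Let $B(d)$ be the number of indices $i$ with $d_i\ge4$. The measure $\mathsf b-\mathsf n$ annihilates odd powers and powers of degree at most $3$, and its moment of order $2l$ has modulus at most $(2l-1)!!$. By \eqref{eq:Lambda}, $(\mu-\Lambda)(\sigma^d)$ vanishes unless all $d_i$ are even and $B(d)>n$. In that case at most $2^{B(d)}$ sets $A$ contribute, and since $y\ge1$,
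\[
(\mu-\Lambda)(\sigma^d)^2\le y^{-n}(4y)^{B(d)}\prod_i\big((d_i-1)!!\big)^2 .
\]
We may therefore assume that $m=2l$. Note that $((2i-1)!!)^2/(2i)!\le1/2$ for $i\ge1$. Writing $[u^l]$ for the coefficient of $u^l$, and using coefficientwise comparisons, we get
\[
\begin{split}
y^n\sum_{|d|=2l}\frac{(\mu-\Lambda)(\sigma^d)^2}{d!}
&\le[u^l]\Big(1+\frac u2+2y\sum_{i\ge2}u^i\Big)^N\le[u^l]\exp\Big(\frac{Nu/2}{1-4yu}\Big)\\
&=\sum_{i=0}^{l-1}\frac{(N/2)^{l-i}}{(l-i)!}\binom{l-1}i(4y)^i\le\frac{(N/2)^l}{l!}\Big(1+\frac{8yl}N\Big)^l .
\end{split}
\]
Insert this in \eqref{eq:Anu}, and use $(2l)!/(2^ll!)=\E G^{2l}$ and $2l\le DK$.
\end{proof}

For $1\le k\le K$, the coefficient of $\beta^k$ in $S_K-\hW_K$ is $E_k+E_k'$, where
\[
E_k=\sum_{n<j\le k}\mu(\Psi_{k,j}),\qquad E_k'=\sum_{j\le\min(k,n)}(\mu-\Lambda)(\Psi_{k,j}).
\]
The constant coefficient vanishes. By \eqref{eq:orth},
\[
\|E_k\|_2^2\le y^{-n}\frac{N^k}{k!}\,\cA_\mu\big((\xi_2+y\xi_+)^k\big),\qquad
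\|E_k'\|_2^2\le\frac{N^k}{k!}\,\cA_{\mu-\Lambda}(\xi^k).
\]
By Claims \ref{cl:local} and \ref{cl:gauss}, Claim \ref{cl:coef} applies to both $\cA_\mu$ and $y^n\cA_{\mu-\Lambda}$, with $v$ as in Claim \ref{cl:gauss}. For small $\kappa$ we have $x=\sqrt{vDK/N}\le1$, and we obtain
\[
\max\big(\|E_k\|_2^2,\|E_k'\|_2^2\big)\le y^{-n}\big(v\lambda+2v\xi(1)\,yx\big)^k .
\]
Now $v\le1+4D\kappa^{3/4}$ and $yx\le\sqrt{vD}\,\kappa^{1/4}$. So, for small $\kappa$, the expression in parentheses is at most $(\rho_0/r)^2$. Since $y^{-n/2}\le e^{-K/8}$, we conclude that
\[
\E\sup_{|\beta|\le r}|S_K-\hW_K|\le\frac{2e^{-K/8}}{1-\rho_0}.
\]
Together with \eqref{eq:approx}, this proves the error bound in Proposition \ref{prop:alg}.

\subsection{The number of operations}
The number of monomials of degree at most $Dn$ in $N$ variables is
\[
M=\binom{N+Dn}{Dn}\le\Big(e+\frac{eN}{Dn}\Big)^{Dn}\le e^{3LDn}\le e^{6DK},
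\]
where we used $N/(Dn)\le Le^L/2$ and $L\ge1$. Also, $N\le e^K$ and $n\le2K$. It is therefore enough to compute \eqref{eq:hW} in $(3^nMN)^{O(1)}$ operations.

Let $k\le K$ and $j\le n$. By \eqref{eq:Psi}, $\Psi_{k,j}$ is a linear combination of the products
\[
H_+(\sigma)^{i_0}\,H_2(\sigma)^{i_1}\,|\sigma|^{2i_2},\qquad i_0\le n,\quad i_1\le K,\quad i_2\le DK,
\]
with coefficients that can be computed in $K^{O(1)}$ operations. We expand $H_+^{i_0}$ in monomials. It remains to evaluate $\Lambda(\sigma^dH_2^{i_1}|\sigma|^{2i_2})$ for $|d|\le Dn$.

For spherical spins, the integrand is homogeneous. Its average vanishes if its degree is odd. If its degree is $2l$, its average is its standard Gaussian average multiplied by $N^l/(N(N+2)\cdots(N+2l-2))$. For Ising spins, \eqref{eq:Lambda} expresses $\Lambda$ as an explicit combination of at most $3^nM$ product measures, in which some coordinates are frozen at $\pm1$ and the others are standard Gaussian. In both cases we thus need Taylor coefficients, of order at most $(D+1)K$, of
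\[
m_d(s,t)=\E\big[X^d\,e^{sQ_1(X)+tQ_2(X)}\big],\qquad|d|\le Dn .
\]
Here $Q_1,Q_2$ are known polynomials of degree at most $2$, and the expectation is only over $X$, a standard Gaussian vector of dimension at most $N$.

Write $sQ_1+tQ_2=\frac12X\cdot JX+a\cdot X+a_0$, where the symmetric matrix $J$, the vector $a$ and the scalar $a_0$ are linear in $(s,t)$. Put $\Gamma=(I-J)^{-1}=\sum_{l\ge0}J^l$. For small $(s,t)$, Gaussian integration and integration by parts give
\[
\begin{split}
m_0&=\exp\Big(a_0+\frac12\,a\cdot\Gamma a+\sum_{l\ge1}\frac{\operatorname{tr}J^l}{2l}\Big),\\
m_{d+e_i}&=(\Gamma a)_i\,m_d+\sum_l\Gamma_{il}\,d_l\,m_{d-e_l},
\end{split}
\]
where $e_i$ are the coordinate vectors. We evaluate these formulas as power series in $(s,t)$, truncated at order $(D+1)K=O(N)$. Each of the at most $M$ series $m_d$ costs $N^{O(1)}$ operations. This completes the proof of Proposition \ref{prop:alg}.
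\qed

\section{Conjecture: the largest zero-free disc}\label{sec:conj}
We have no reason to believe that $\Omega$ is the largest domain in which Theorem \ref{th:main} holds. Some guidance is provided by the random energy model, which is formally the limit of the pure Ising $p$-spin models as $p\to\infty$. Its complex phase diagram was found by Derrida \cite{Derrida} and proved by Kabluchko and Klimovsky \cite{KK}. There $\beta_2=\sqrt{\log2}$ and $\beta_c=\sqrt{2\log2}$, and the phase containing the origin is the interior of the convex hull of the disc $|\beta|\le\beta_2$ and the points $\pm\beta_c$. In particular, zeros accumulate at $\pm i\beta_2$. We expect this last feature to persist, but we have not proved it.

\begin{conj}
Suppose that $\beta_2<\beta_c$. Then, for every $\epsilon>0$, with high probability $Z_N$ has a zero in $|\beta-i\beta_2|<\epsilon$.
\end{conj}

If this is true, then the disc of \cite{BHLLR} is the largest zero-free disc centered at the origin, and a domain of a different shape is necessary in Theorem \ref{th:main}. The Taylor series of $\log Z_N$ would then diverge with high probability at every $b\in(\beta_2,\beta_c)$, although by Corollary \ref{cor:taylor} its partial sum of order $\lfloor\kappa N\rfloor$ is exponentially accurate there.

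\end{document}
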